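\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

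\begin{document}
\title[The global Whitney fibering conjecture]{Lipschitz Arc-wise Analytic Stratification and the Global Whitney Fibering Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Whitney's fibering conjecture for all complex analytic spaces. It was known for germs and for algebraic varieties. We show that every reduced complex space has a canonical analytic stratification that is locally trivial along each stratum by a homeomorphism which is at the same time holomorphic in the parameter, arc-wise analytic, subanalytic and bi-Lipschitz. The same holds for real analytic sets given by global equations. Bi-Lipschitz cannot be replaced by $C^1$.

The proof uses a semicontinuous invariant, defined by the discriminants of finitely many projections, and an interpolation formula that has no preferred direction.
\end{abstract}

\maketitle
\tableofcontents

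\part*{Introduction and statement of results.}

The following problem goes back to Whitney's paper of 1965.

\begin{conjecture*}[Whitney fibering conjecture, {\cite[\S 9]{W}}]
A closed analytic subset of an open set $U\subset\C^N$ can be stratified in such a way that the following holds at each point $p_0$ of each stratum $S$. There are neighborhoods $S_0$, $N_0$, $U_0$ of $p_0$ in $S$, in the normal plane to $S$, and in $U$, and a homeomorphism $\phi:S_0\times N_0\to U_0$ preserving the strata, such that $\phi(p,p_0)=p$, $\phi(p_0,q)=q$, and each $\phi(\cdot,q)$ is a holomorphic embedding.
\end{conjecture*}

Hardt and Sullivan \cite{HS} treated germs and projective varieties. Parusi\'nski and P\u aunescu \cite[Theorems 7.6 and 9.2]{PP} treated germs and algebraic varieties, both real and complex, and obtained a much better $\phi$. Their trivialization is arc-wise analytic (Definition \ref{def:aaa}), and it is regular, meaning that it changes the distance to the stratum by a bounded factor. See also the survey \cite{Psurvey}.

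These results leave two questions. First, the conjecture asks for one stratification of the whole set. For a transcendental analytic set the known constructions stratify a small neighborhood of a given point, and the strata depend on local coordinates, so they do not glue. Second, one would like $\phi$ to control all distances, and not only the distance to the stratum. We settle both questions.

\subsection{Statement of main results}

\begin{thm*}[Theorem \ref{thm:main}]
Let $\cX$ be a complex space and let $\cV$ be a locally finite family of closed analytic subsets of $\cX$. Then $\cX$ has a canonical analytic stratification, compatible with $\cV$, that admits local bi-Lipschitz arc-wise analytic trivializations along every stratum.
\end{thm*}

Canonical means that the construction commutes with isomorphisms and with restriction to open subsets. No compactness or global embedding is assumed. The theorem contains Whitney's conjecture (Corollary \ref{cor:whitney}). Its real version is Theorem \ref{thm:real}, and the two together contain \cite[Theorem 7.6]{PP}. Whitney's family of four lines shows that the trivializations cannot be $C^1$ diffeomorphisms (Example \ref{ex:four}).

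For algebraic varieties the stratification is algebraic and the trivializations are semialgebraic. We also strengthen the complex case of \cite[Theorem 9.3]{PP}.

\begin{thm*}[Theorem \ref{thm:families}]
An algebraic family of complex projective varieties is locally trivial over each stratum of an algebraic stratification of the base, by trivializations that are semialgebraic, bi-Lipschitz and arc-wise analytic.
\end{thm*}

\subsection{Lipschitz equisingularity}
Generic bi-Lipschitz triviality is due to Mostowski \cite{M} for complex analytic germs and to Parusi\'nski \cite{P} for subanalytic sets. Their trivializations are flows of Lipschitz vector fields. Valette \cite{V} constructed semialgebraic bi-Lipschitz trivializations. None of these methods gives holomorphic leaves. In valued fields, arc-wise analyticity was related to Lipschitz stratifications by Cubides Kovacsics and Halupczok \cite{CH}.

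From Mostowski we borrow two ideas: to use several projections at once, and to extend a trivialization from one skeleton to the next. We do not use the existence of Lipschitz stratifications. The weights in our interpolation formula are modelled on those of the Whitney interpolation in \cite[Appendix I]{PP}. That interpolation acts along a fixed coordinate direction and is Lipschitz in that direction. Ours is an implicit equation involving all directions.

\subsection{Zariski equisingularity and canonical stratifications}
For hypersurfaces, Zariski \cite{Z} defined a canonical stratification by successive generic discriminants, and Hironaka \cite{H79} proved the semicontinuity needed in the algebraic case. This stratification is bi-Lipschitz trivial along its strata of codimension two \cite{PP2}. For surfaces in $\C^3$, generic Zariski equisingularity is characterized in \cite{PP3} by a lexicographically semicontinuous sequence of multiplicities and indices of generalized discriminants.

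Our invariant, the \emph{signature}, is of this kind, but is built from a different system of discriminants. Its constancy implies triviality (Theorem \ref{thm:local}). Minimizing it over all embeddings, equations and transverse slices makes it intrinsic in any codimension. The locus where it jumps is then globally analytic (Theorem \ref{thm:generic}).

\subsection*{Notation and terminology.}
Complex spaces are reduced and of finite dimension, and $\K$ is $\R$ or $\C$. An \emph{analytic stratification} is a filtration $\cX=\cX_d\supset\dots\supset\cX_0\supset\cX_{-1}=\emptyset$ by closed analytic subsets, with each $\cX_i\setminus\cX_{i-1}$ empty or a manifold of dimension $i$. The strata are the connected components of these differences.

We write $(t,x)\in\C^m\times\C^n$ and $f_t=f(t,\cdot)$, and $X_t\subset\C^n$ is the fiber of $X\subset\C^{m+n}$. Germs are represented on sufficiently small neighborhoods of the origin. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the points considered, and $a\asymp b$ if $a\lesssim b\lesssim a$. The letter $c$ denotes a small positive constant, also independent of the points, which may be decreased finitely many times.

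Two consequences of the Cauchy estimates are used throughout. Let $g$ be holomorphic on a ball of radius $c$.
\begin{itemize}
\item \emph{Schwarz lemma:} $|g(s)-g(0)|\lesssim|s|\sup|g|$.
\item \emph{Uniform implicit function theorem:} if $g(0,0)=0$, and $g(t,\zeta)$ and $\partial_\zeta g(0,0)^{-1}$ are bounded, then $g=0$ has a holomorphic solution $\zeta(t)=O(|t|)$ on a ball whose radius depends only on $c$ and these bounds. Along this solution $(\partial_\zeta g)^{-1}$ is bounded.
\end{itemize}

\part{Trivializations and discriminant towers.}

\section{Definitions and basic properties}

\begin{defi}[{\cite[Definition 1.2]{PP}}]\label{def:aaa}
Let $\rho:\Omega\to B$ be a $\K$-analytic map to a manifold. A map $\Phi:B\times\Omega_0\to\Omega$ is an \emph{arc-wise analytic trivialization} of $\rho$ if
\begin{enumerate}
\item $\Phi$ is a subanalytic homeomorphism and $\rho(\Phi(t,q))=t$;
\item for each real analytic arc $q(s)$ in $\Omega_0$, the map $\Phi(t,q(s))$ is real analytic in $(t,s)$ and $\K$-analytic in $t$;
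\item $\Phi^{-1}$ sends real analytic arcs to real analytic arcs;
\item for some $\K$-analytic stratifications $\{Z_i\}$ of $\Omega_0$ and $\{Y_i\}$ of $\Omega$, $\Phi$ induces real analytic diffeomorphisms $B\times Z_i\to Y_i$.
\end{enumerate}
\end{defi}

The sets $\Phi(B\times\{q\})$ are the \emph{leaves}, and $\Phi$ \emph{preserves} a set if that set is a union of leaves.

Let $\rho:(\cX,p)\to(S,p)$ be a $\K$-analytic retraction onto a submanifold. By a \emph{Lipschitz fibration of $\rho$} we mean a bi-Lipschitz arc-wise analytic trivialization of $\rho$ such that $B$, $\Omega_0$, $\Omega$ are neighborhoods of $p$ in $S$, $\rho^{-1}(p)$, $\cX$, and
\[
\Phi(t,p)=t,\qquad\Phi(p,q)=q.
\]
Distances are those of any local embedding in $\K^N$.

We shall construct Lipschitz fibrations from germs of analytic sets
\begin{equation}\label{flag}
\C^{m+n}=X^n\supset X^{n-1}\supset\dots\supset X^0=\C^m\times\{0\}\supset X^{-1}=\emptyset
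\end{equation}
such that each $X^i\setminus X^{i-1}$ is a manifold of dimension $m+i$ on which $t$ is a submersion.

\begin{defi}
Let $B\subset\C^m$ and $U\subset\C^n$ be balls centered at $0$. A \emph{motion} is a map $\tau:B\times U\to\C^n$, holomorphic in $t$ and uniformly Lipschitz in $x$, with $\tau(0,x)=x$ and $\tau(t,0)=0$. It is \emph{$j$-adapted} to \eqref{flag} if
\begin{enumerate}
\item[(M1)] for $i\le j$, $\tau(t,x)\in X^i_t$ if and only if $x\in X^i_0$;
\item[(M2)] $\tau$ is real analytic on $B\times(U\setminus X_0^j)$ and on $B\times(X^i_0\setminus X^{i-1}_0)$ for $i\le j$;
\item[(M3)] $\tau(t,\beta(\tilde x))$ is real analytic, for some finite composition $\beta:\widetilde U\to U$ of real analytic blowings-up with smooth nowhere dense centers.
\end{enumerate}
\end{defi}

By the Schwarz lemma every motion satisfies
\begin{equation}\label{nearid}
|\tau(t,x)-\tau(t,x')-(x-x')|\lesssim|t|\,|x-x'|.
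\end{equation}
So, after shrinking $B$, the map $(t,x)\mapsto(t,\tau(t,x))$ is a bi-Lipschitz homeomorphism onto a neighborhood of the origin. As $\beta$ is proper, (M3) makes it subanalytic.

\begin{prop}\label{prop:motion}
Let $\tau$ be an $(n-1)$-adapted motion. Then every holomorphic retraction $\rho:(\C^{m+n},0)\to(X^0,0)$ has a Lipschitz fibration. In condition {\rm(4)} one may take the stratification \eqref{flag} and its trace on $\rho^{-1}(0)$.
\end{prop}

\begin{proof}
We adapt \cite[Proposition 7.4 and Lemma 2.10]{PP}. Let $\Phi_0(t,x)=(t,\tau(t,x))$. The map $\rho(\Phi_0(\theta,x))-\theta$ is holomorphic in $\theta$, Lipschitz in $x$, and zero for $x=0$. Hence $\rho(\Phi_0(\theta,x))=t$ has a unique small solution $\theta(t,x)$, which is Lipschitz and holomorphic in $t$. By the implicit function theorem, $\theta$ has the analyticity properties in (M2) and (M3).

Put $\Phi_1(t,x)=\Phi_0(\theta(t,x),x)$. This map is subanalytic and bi-Lipschitz. It satisfies (2), because germs of analytic arcs lift through blowings-up with smooth centers. It satisfies (4), because a bi-Lipschitz real analytic homeomorphism of manifolds is a diffeomorphism.

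For (3), let $\gamma(s)$ be an analytic arc germ. For $s\ge0$ the subanalytic arc $\Phi_1^{-1}\circ\gamma$ is a convergent Puiseux series. Suppose that it has a non-integer exponent. Let $\alpha$ be the smallest one and let $\gamma_1$ be the sum of the terms of lower order. Then $|\Phi_1(\gamma_1(s))-\gamma(s)|\asymp s^\alpha$, which is impossible for two analytic arcs. So the series defines an analytic arc, whose image under $\Phi_1$ equals $\gamma$ for $s\ge0$, and hence for all small $s$.

Finally let $\psi=\Phi_1(0,\cdot)$ and $\Phi(t,q)=\Phi_1(t,\psi^{-1}(q))$. Since $\rho$ is a submersion on each leaf, it is a submersion on each stratum. So \eqref{flag} induces a stratification of $\rho^{-1}(0)$, and $\Phi$ has all the required properties.
\end{proof}

\section{Discriminant towers and the signature}\label{sec:towers}

Let $\mm$ be the maximal ideal of $\C\{x\}$, where $x\in\C^n$ and $n\ge1$. For $u\in\mm^{\oplus(n-j)}$ and a linear map $\pi:\C^n\to\C^j$, let
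\[
\mu(u,\pi)=\dim_\C\C\{x\}/(u,\pi)
\]
be the \emph{colength}. If it is finite, each linear form $\ell$ has a characteristic polynomial $\chi_{u,\pi,\ell}(z;w)$, $z\in\C^j$, whose roots are the values of $\ell$ on $V(u)\cap\pi^{-1}(z)$. Its \emph{reduced discriminant} and its \emph{defect} are recalled in Appendix \ref{app:disc}.

\subsection{Construction}
Let $0\ne f\in\mm$. We define functions $h_n=f,h_{n-1},\dots,h_1\in\mm$, and we put
\[
u^j=(h_n,\dots,h_{j+1}),\qquad X^j=V(u^j),\qquad X^n=\C^n.
\]
We also define finite lists $\cL_j$ of linear maps $\C^n\to\C^j$ that are finite on $X^j$, starting from $\cL_n=\{\mathrm{id}\}$.

At level $j=n-1,\dots,0$ we are given $\cL_{j+1}$ and $X^j$, with $\dim X^j=j$. We choose a finite set $\Gamma_j\subset\R^j$ and a basis $\ell_1,\dots,\ell_n$ of linear forms with real coefficients; the basis depends on $j$. For $\gamma\in\Gamma_j$ define $\pr_\gamma:\C^{j+1}\to\C^j$ by $\pr_\gamma(z)=(z_i-\gamma_iz_{j+1})_{i\le j}$. The list $\cL_j$ consists of the maps
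\[
\pi=\pr_\gamma\circ\hat\pi,\qquad \hat\pi\in\cL_{j+1},\ \gamma\in\Gamma_j.
\]
We call $\hat\pi$ the \emph{parent} of $\pi$ and denote its last component by $\ell_0$. The choice is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\mu(u^j,\pi)$ and $\mu(u^{j+1},(\pi,\ell_i))$ are finite for all $\pi\in\cL_j$ and $1\le i\le n$;
\item[(A2)] no nonzero polynomial of degree $\le2^n\max_{\pi\in\cL_j}\mu(u^j,\pi)$ vanishes on $\Gamma_j$.
\end{enumerate}

Admissible choices always exist. Pick $\gamma_0\in\R^j$ such that the line $\C\cdot(\gamma_0,1)$ lies in none of the hypersurface germs $\hat\pi(X^j)$. Then the colengths $\mu(u^j,\pr_\gamma\circ\hat\pi)$ are bounded for $\gamma$ near $\gamma_0$, and a grid near $\gamma_0$ with enough points satisfies (A2). Now choose the $\ell_i$ so that none vanishes identically on a branch of one of the curves $X^{j+1}\cap\ker\pi$.

For $\pi\in\cL_j$ put
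\begin{equation}\label{W}
\varphi_\pi(x)=\prod_{i=1}^n\chi_{u^j,\pi,\ell_i}(\pi x;\ell_i(x)),\qquad v_\pi=(u^{j+1},\varphi_\pi),\qquad W_\pi=V(v_\pi).
\end{equation}
Then $X^j\subset W_\pi\subset X^{j+1}$. Modulo $\pi$, the function $\varphi_\pi$ equals $(\ell_1\cdots\ell_n)^{\mu(u^j,\pi)}$. By additivity of intersection multiplicities,
\begin{equation}\label{muW}
\mu(v_\pi,\pi)=\mu(u^j,\pi)\sum_{i=1}^n\mu(u^{j+1},(\pi,\ell_i))<\infty.
\end{equation}
Let $\Delta_\pi(z)\not\equiv0$ be the product of the reduced discriminants of the polynomials $\chi_{v_\pi,\pi,\ell_i}$, $0\le i\le n$. If $j\ge1$, let $\pi_1$ denote the first component of $\pi$ and put
\[
h_j(x)=\prod_{\pi\in\cL_j}\pi_1(x)\,\Delta_\pi(\pi x).
\]
Each $\pi$ is finite on $X^j$, so $h_j$ vanishes on no component of $X^j$. Thus $\dim X^{j-1}=j-1$ and the construction continues.

\begin{defi}
A \emph{scheme} for $f$ is a sequence of admissible choices at the levels $n-1,\dots,0$. At level $j$, let $a_j$ be the sum of the colengths in (A1), and let $b_j$ be the sum of the defects of all the $\chi_{v_\pi,\pi,\ell_i}$. The \emph{signature} $\nu(f)$ is the lexicographic minimum of
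\[
(a_{n-1},b_{n-1},\dots,a_0,b_0)\in\N^{2n}
\]
over all schemes. A scheme attaining the minimum is \emph{minimal}.
\end{defi}

\subsection{Semicontinuity}

\begin{prop}\label{prop:usc}
Fix a minimal scheme for $f$. There is a polynomial $a$ in finitely many Taylor coefficients, with $a(f)\ne0$, such that every $g\in\mm$ with $a(g)\neq0$ is nonzero and satisfies $\nu(g)\le\nu(f)$. If moreover $\nu(g)=\nu(f)$, then the fixed scheme is a scheme for $g$, with the same colengths and defects as for $f$.
\end{prop}

\begin{proof}
We use the Zariski topology of Appendix \ref{app:disc}. Let $\Sigma_j$ be the set of $g\ne0$ for which the fixed choices at the levels $\ge j$ are admissible and give the same colengths and defects as for $f$. In particular $\Sigma_n=\mm\setminus\{0\}$. Suppose, by descending induction, that $u^j$ depends regularly on $g\in\Sigma_{j+1}$.

By Lemma \ref{lem:regular}, on a neighborhood of $f$ in $\Sigma_{j+1}$ no colength in (A1) exceeds its value at $f$. So the choice at level $j$ remains admissible, and either $a_j$ drops or all these colengths are unchanged. Where they are unchanged, $\varphi_\pi$ is regular in $g$, and by \eqref{muW} so are the $\chi_{v_\pi,\pi,\ell_i}$. On a smaller neighborhood no defect exceeds its value at $f$, so either $b_j$ drops or $g\in\Sigma_j$. On $\Sigma_j$ the function $h_j$ is regular, which continues the induction.

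If $a_j$ or $b_j$ drops, then any admissible choices at the lower levels show that $\nu(g)<\nu(f)$. So on a neighborhood $\{a\ne0\}$ of $f$, either $\nu(g)<\nu(f)$ or $g\in\Sigma_0$.
\end{proof}

\subsection{The tower of a family}\label{ss:family}
Let $f\in\C\{t,x\}$ satisfy $f(t,0)\equiv0$ and $f_0\ne0$, and suppose that $\nu(f_t)$ is constant. By Proposition \ref{prop:usc}, a minimal scheme for $f_0$ is a scheme for every $f_t$ with $t$ small, with the same colengths and defects. By Lemma \ref{lem:family}, applied level by level, the functions $\varphi_\pi$, $\Delta_\pi$, $h_j$ are holomorphic in $t$ and the other variables jointly.

From now on $X^j$ and $W_\pi$ denote the total spaces in $\C^{m+n}$, and $\bar\pi(t,x)=(t,\pi x)$. For $j\le n-1$ and $\pi\in\cL_j$, Lemma \ref{lem:family} and \eqref{W} give the following.
\begin{enumerate}
\item[(T1)] $X^j$ and $W_\pi$ have pure dimension $m+j$, and their fibers have pure dimension $j$. On each of them $\bar\pi$ is finite and open. Moreover $X^0=\C^m\times\{0\}$.
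\item[(T2)] Over $\{\Delta_\pi\ne0\}$, the set $W_\pi$ is locally a disjoint union of holomorphic sheets, and $X^j$ is the union of some of them. For $0\le i\le n$, the values of $\ell_i$ on two sheets agree everywhere or nowhere. The part of $X^j$ over $\{\Delta_\pi=0\}$ lies in $X^{j-1}$.
\item[(T3)] If $x\in X^{j+1}_t$, $y\in X^j_t$, $\pi x=\pi y$, and $\ell_i(x)=\ell_i(y)$ for some $i\ge1$, then $(t,x)\in W_\pi$.
\end{enumerate}
In particular the $X^j$ form a filtration as in \eqref{flag}. We call it the \emph{tower} of $f$.

\part{Equisingularity.}

\section{Constant signature implies Lipschitz arc-wise analytic triviality}

\begin{thm}\label{thm:local}
Let $f\in\C\{t,x\}$, with $f(t,0)\equiv0$ and $f_0\neq0$, and suppose that $\nu(f_t)$ is constant. Then every holomorphic retraction $\rho$ of $(\C^{m+n},0)$ onto $\C^m\times\{0\}$ has a Lipschitz fibration $\Phi$ that satisfies {\rm(4)} of Definition \ref{def:aaa} for the tower of $f$. The zero set of each factor of $f$ is a union of strata of the tower, and so is preserved by $\Phi$.

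If $f$ and $\rho$ are real, then $\Phi$ commutes with complex conjugation. If they are Nash, then $\Phi$ is semialgebraic.
\end{thm}

\begin{rem}[Plan of the proof]
The identity is a $0$-adapted motion. By Proposition \ref{prop:motion}, the main task is to turn a $(j-1)$-adapted motion $\tau$ into a $j$-adapted motion $\Psi$, for $1\le j\le n-1$. We first show that $\tau$ preserves $X^j$ up to an error bounded by the distance to $X^{j-1}$. On $X^j$ we correct this error in the normal direction. We then extend the correction to the ambient space by solving the explicit equation \eqref{E}.

The holomorphic functions to which Lemma \ref{lem:valency} is applied below all belong to subanalytic families; see Remark \ref{rem:definable}.
\end{rem}

\subsection{A proper projection at every scale}

We use two classical theorems \cite[\S\S15--17]{Ch}. Let $v_j$ be the volume of the unit ball of $\C^j$. By Bishop's theorem, a sequence of analytic sets of pure dimension $j$ with locally bounded volumes has a subsequence converging to an analytic set, empty or of pure dimension $j$, and volume is lower semicontinuous under this convergence. By Stoll's theorem, an analytic subset of $\C^n$ of pure dimension $j$, whose volume in $\{|z|<R\}$ is at most $Dv_jR^{2j}$ for all $R$, is algebraic of degree $\le D$.

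\begin{lem}\label{lem:box}
Let $0\le j\le n-1$.
\begin{enumerate}
\item[(a)] Let $(t_l,x_l)\to0$ and $r_l\to0^+$. Along a subsequence, $(X^j_{t_l}-x_l)/r_l$ converges to an algebraic set $V^j$, empty or of pure dimension $j$. For some $\pi\in\cL_j$ the function $|z|/(1+|\pi z|)$ is bounded on $V^j$.
\item[(b)] There is $K\ge1$ such that, for all small $(t,x)$ and all small $r>0$, there are $\pi\in\cL_j$ and $R\in[r,Kr]$ with
\[
X^j_t\cap\{w:\ |\pi(w-x)|\le2r,\ R\le|w-x|\le3R\}=\emptyset.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\mu=\max_{\pi\in\cL_j}\mu(u^j,\pi)$, computed at $t=0$. The colength is Zariski upper semicontinuous in the projection, and $U(n)$ is Zariski dense in $GL_n(\C)$. So in suitable unitary coordinates every coordinate projection to $\C^j$ has colength $\le\mu$. Near the origin it is then at most $\mu$-to-one on each $X^j_t$. By Wirtinger's formula, the volume of $X^j_t$ in a small ball of radius $R$ is at most $\binom nj\mu v_jR^{2j}$. Hence, along a subsequence, all the limits $V^0\subset\dots\subset V^n=\C^n$ exist, and $V^j$ is algebraic of degree $\le2^n\mu$.

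We find $\pi$ by descending induction on $j$. Suppose that $\hat\pi\in\cL_{j+1}$ works for $V^{j+1}$ and that $V^j\ne\emptyset$. Then $\hat\pi(V^j)$ is a hypersurface in $\C^{j+1}$ of degree $\le2^n\mu$. By (A2), the top degree form of its equation is nonzero at $(\gamma,1)$ for some $\gamma\in\Gamma_j$. This vector spans $\ker\pr_\gamma$, so $\pr_\gamma\circ\hat\pi$ works for $V^j$.

(b) Otherwise take counterexamples $(t_l,x_l,r_l)\to0$ with $K=l$, and apply (a). For some $R_0\ge1$ the compact set $\{|\pi z|\le2,\ R_0\le|z|\le3R_0\}$ misses $V^j$. Then $R=R_0r_l$ works for large $l$, a contradiction.
\end{proof}

\subsection{The error of the previous motion}
Until the end of Subsection \ref{ss:step} we fix $1\le j\le n-1$ and a $(j-1)$-adapted motion $\tau$. We write
\[
X=X^j,\qquad Z=X^{j-1},\qquad d(x)=\dist(x,Z_0).
\]
By \eqref{nearid} and (M1), $\frac12d(x)\le\dist(\tau(t,x),Z_t)\le2d(x)$ for small $(t,x)$.

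\begin{lem}\label{lem:error}
If $(t_0,x)$ is small and $w=\tau(t_0,x)\in X_{t_0}$, then $\dist(x,X_0)\lesssim|t_0|\,d(x)$.
\end{lem}

\begin{proof}
By continuity it is enough to treat a dense set of points $(t_0,w)\in X$. By (T1) we may therefore assume, for every $\pi\in\cL_{j-1}$ with parent $\hat\pi$, that $(t_0,\hat\pi w)$ is not in the image of $W_\pi$ and that $(t_0,\pi w)$ is not in the image of $X^{j-2}$. In particular $w\notin Z_{t_0}$.

Apply Lemma \ref{lem:box}(b) to $Z$ at $(t_0,w)$, with $r=C_0\dist(w,Z_{t_0})$, where $C_0>1$ exceeds the norms of all members of $\cL_{j-1}$. We get $\pi\in\cL_{j-1}$ and $R$. The part of $Z_{t_0}$ in $\{|\pi(\cdot-w)|<2r,\ |\cdot-w|<R\}$ is nonempty. The map $\pi$ from this part to the ball of radius $2r$ about $\pi w$ is proper and open, hence onto. So there is $y_0\in Z_{t_0}$ with
\[
\pi y_0=\pi w,\qquad|y_0-w|\lesssim d(x).
\]
Let $(t,y(t))$ be the leaf of $\tau$ through $(t_0,y_0)$. It lies in $Z\setminus X^{j-2}$, so $\Delta_\pi(t,\pi y(t))$ has no zero by (T2).

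Let $\ell_0,\dots,\ell_n$ be the forms of level $j-1$ attached to $\pi$. By (T2), the distinct values of $\ell_0$ on the fiber of $W_\pi$ over $(t,\pi y(t))$ are holomorphic functions $\alpha_1(t),\dots,\alpha_k(t)$, no two of which ever agree. Number them so that $\alpha_1(t_0)$ is the closest to $\ell_0(w)$, and put
\[
\alpha(t)=\alpha_1(t)+\ell_0(w)-\alpha_1(t_0).
\]
The maps $(\pi,\ell_0)$ and $\hat\pi$ differ by a linear automorphism of $\C^j$, and we identify them. By the choice of $w$, $\alpha(t_0)\ne\alpha_i(t_0)$ for all $i$. Lemma \ref{lem:valency}(c) and the Schwarz lemma, applied to $\alpha_1-\alpha_i$, give
\[
|(\alpha-\alpha_i)(t)-(\alpha-\alpha_i)(t_0)|\lesssim|t-t_0|\,|(\alpha_1-\alpha_i)(t_0)|\le2|t-t_0|\,|(\alpha-\alpha_i)(t_0)|.
\]
Thus for $|t-t_0|<c$ the point $(t,\pi y(t),\alpha(t))$ avoids the image of $W_\pi$. This image contains the image of $Z$, which contains $\{\Delta_{\hat\pi}=0\}$. So the point lifts to a holomorphic section $(t,w(t))$ of $X\setminus W_\pi$ with $w(t_0)=w$.

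By (T3) none of the functions $\ell_i(w(t)-y(t))$, $i\ge1$, has a zero. Lemma \ref{lem:valency}(c) gives $|w(t)-y(t)|\lesssim d(x)$ on a smaller ball. By \eqref{nearid}, $|y(t)-\tau(t,x)|\lesssim d(x)$ as well. So $w(t)-\tau(t,x)$ is $O(d(x))$ and vanishes at $t_0$. The Schwarz lemma yields $|w(0)-x|\lesssim|t_0|d(x)$.
\end{proof}

\subsection{Charts along the leaves and the normal correction}

\begin{lem}\label{lem:chart}
For small $y\in X_0$ there are holomorphic maps $q_y(s)\in X_t$, defined for $s=(t,\xi)\in\C^m\times\C^j$, $|s|<c$, which form a subanalytic family and satisfy:
\begin{enumerate}
\item[(a)] $|q_y(s)-\tau(t,y)|\lesssim|s|\,d(y)$, and $|\partial_\xi q_y(0)v|\gtrsim d(y)|v|$ for $v\in\C^j$;
\item[(b)] for each $s$ and each $w\in X_t$ near the origin there is $w_0\in X_0$ with
\[
|(w-q_y(s))-(w_0-y)|\lesssim|s|\,|w_0-y|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $d=d(y)$. Given $w=\tau(t,x)\in X_t$, let $w_0\in X_0$ be a closest point to $x$. By Lemma \ref{lem:error},
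\[
|x-w_0|\lesssim|t|\,(d+|w_0-y|+|x-w_0|).
\]
For small $t$ the last term can be absorbed on the left. With \eqref{nearid} this gives
\begin{equation}\label{star}
|(w-\tau(t,y))-(w_0-y)|\lesssim|t|\,(d+|w_0-y|).
\end{equation}
If $d=0$, take $q_y(s)=\tau(t,y)$.

Let $d>0$. Apply Lemma \ref{lem:box}(b) to $X$ at $(0,y)$ with $r=d/(8K)$. We get $\pi\in\cL_j$ and $R\le d/8$. By \eqref{star}, for $|t|<c$ no $w\in X_t$ satisfies both $|\pi(w-\tau(t,y))|\le r$ and $|w-\tau(t,y)|=2R$. Hence the nonempty set
\[
X'=X\cap\{|t|<c,\ |\pi(w-\tau(t,y))|<r,\ |w-\tau(t,y)|<2R\}
\]
is proper and open over the tube $\{|t|<c,\ |z-\pi\tau(t,y)|<r\}$, and so maps onto it. Moreover $X'$ misses $Z$, because $2R<d/2$. By (T2), $\Delta_\pi$ has no zero on the tube. The tube is simply connected, so $X'$ is a disjoint union of sheets $q_1,\dots,q_k$. We parametrize them by
\[
\pi q_a(t,\xi)=\pi\tau(t,y)+r\xi,\qquad|\xi|<1.
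\]
Let $q_y=q_1$ be the sheet through $y$. We have $|q_a-\tau(\cdot,y)|\lesssim r\asymp d$, and (a) follows. Put $\epsilon_a=|q_a(0)-q_1(0)|$. By the Cauchy estimates, (T2) and Lemma \ref{lem:valency}(c), on a ball of uniform radius we have
\begin{equation}\label{sheets}
|\partial_\xi q_a|\lesssim r,\qquad|q_a-q_1|\lesssim\epsilon_a.
\end{equation}

To prove (b), fix a small $c_1>0$, and then decrease $c$. Suppose first that $|w-\tau(t,y)|\ge c_1r$. Then \eqref{star} gives $d\lesssim|w_0-y|$, and (b) follows from \eqref{star} and (a).

Otherwise $w=q_a(t,\xi+\eta)$ for some $a$ and some small $\eta$, and we take instead $w_0=q_a(0,\eta)$. Then
\[
r|\eta|=|\pi(w_0-y)|\lesssim|w_0-y|,\qquad\epsilon_a\lesssim|w_0-y|+r|\eta|\lesssim|w_0-y|.
\]
By \eqref{sheets}, the holomorphic map $(t',\xi')\mapsto q_a(t',\xi'+\eta)-q_1(t',\xi')$ is $O(|w_0-y|)$ on a ball of uniform radius. Its values at $0$ and at $s$ are $w_0-y$ and $w-q_y(s)$. The Schwarz lemma gives (b).
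\end{proof}

For $y\in X_0\setminus Z_0$ let $P_y$ be the orthogonal projection onto $T_yX_0$. By Lemma \ref{lem:chart}(a), the uniform implicit function theorem applies to $P_y(q_y(t,\xi)-\tau(t,y))/d(y)=0$ and gives a solution $\xi_y(t)=O(|t|)$. For $y\in Z_0$ let $\xi_y=0$. Put
\[
\sigma_y(t)=q_y(t,\xi_y(t))\in X_t,\qquad n_y(t)=\sigma_y(t)-\tau(t,y).
\]
Then
\begin{equation}\label{normal}
|n_y(t)|\lesssim d(y),\qquad\text{and}\qquad P_yn_y(t)=0\ \text{ if }y\notin Z_0.
\end{equation}
For $y\notin Z_0$, the affine space $\tau(t,y)+\ker P_y$ meets the manifold $X_t\setminus Z_t$ transversally at $\sigma_y(t)$, and $\sigma_y(0)=y$. These properties determine $\sigma_y$. By (M2) and the implicit function theorem, $\sigma_y(t)$ is real analytic in $(t,y)$ for $y\in X_0\setminus Z_0$.

\subsection{Equations of controlled size}
For small $x\notin X_0$ we write $\delta=\dist(x,X_0)$, and $y$ denotes a point of $X_0$ with $|x-y|=\delta$. For $s=(t,\xi,\zeta)\in\C^m\times\C^j\times\C^n$ put
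\[
z_x(s)=q_y(t,\xi)+x-y+\delta\zeta.
\]

\begin{lem}\label{lem:chow}
There is a vector-valued holomorphic germ $F(t,z)$ with zero set $X$ such that
\begin{equation}\label{chow}
|F(t,z_x(s))|\lesssim|F(0,x)|\qquad\text{for }|s|<c.
\end{equation}
\end{lem}

\begin{proof}
We use the coefficients of a local Chow form. Choose a splitting $z=(z',z'')\in\C^j\times\C^{n-j}$, defined over $\R$, with $|z''|\lesssim|z'|$ on $X_0$. Let $\lambda=(A,\ell)$ range over a small ball $\Lambda$ about $0$ in $\mathrm{Hom}(\C^{n-j},\C^j\times\C)$. Put
\[
\Theta(t,z,\lambda)=\prod_v\ell(v),
\]
where $v$ runs, with multiplicities, over the small solutions of $u^j(t,z+(Av,v))=0$. For $(t,z)=0$ the only such solution is $v=0$. So $\Theta$ is holomorphic near $\{0\}\times\overline\Lambda$, and the solutions tend to $0$ with $(t,z)$, uniformly in $A$. Also $\Theta(t,z,\cdot)\equiv0$ if and only if $z\in X_t$.

Let $F(t,z)$ be the vector of Taylor coefficients of $\Theta(t,z,\cdot)$ at $0$, up to the order given by Lemma \ref{lem:valency}. By that lemma, for the balls $\Lambda'\subset\frac12\Lambda$ of any fixed radius,
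\begin{equation}\label{remez}
\sup_{\Lambda'}|\Theta(t,z,\cdot)|\asymp|F(t,z)|.
\end{equation}
In particular $V(F)=X$. Take a point of $\frac14\Lambda$ at which $|\Theta(0,x,\cdot)|\gtrsim|F(0,x)|$. By the Cauchy estimates it is the center of a ball $\Lambda_x$, of radius independent of $x$, such that $\Theta(0,x,\cdot)$ has no zero on the doubled ball $2\Lambda_x\subset\frac12\Lambda$.

We claim that $\Theta(t,z_x(s),\lambda)\ne0$ for $\lambda\in\Lambda_x$ and $|s|<c$. Otherwise there is a point $w=z_x(s)+(Av,v)\in X_t$ with $\ell(v)=0$. Take $w_0$ from Lemma \ref{lem:chart}(b). Since $\delta\le|w_0-x|$ and $|w_0-y|\le2|w_0-x|$, we get
\[
|(Av,v)-(w_0-x)|\lesssim|s|\,|w_0-x|.
\]
Write $w_0-x=(v',v'')$. For small $s$ it follows that $|v''|\asymp|w_0-x|>0$ and
\[
|v'-Av''|+|\ell(v'')|\lesssim|s|\,|v''|.
\]
So a perturbation $(A',\ell')$ of $\lambda$, of size $O(|s|)$, satisfies $v'=A'v''$ and $\ell'(v'')=0$. It is a zero of $\Theta(0,x,\cdot)$ in $2\Lambda_x$, a contradiction.

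Lemma \ref{lem:valency}(c), in the variable $s$, now gives $|\Theta(t,z_x(s),\lambda)|\lesssim|\Theta(0,x,\lambda)|$ for $\lambda\in\Lambda_x$. By \eqref{remez} this proves \eqref{chow}.
\end{proof}

Let $F_i$ be the tensor of partial derivatives of $F$ of order $i$ in $z$, and put $M=M(x)=|F(0,x)|$. The Cauchy estimates in $\zeta$ give, for each fixed $i$,
\begin{equation}\label{cauchy1}
|F_i(t,z_x(s))|\lesssim\delta^{-i}M.
\end{equation}
If $y\notin Z_0$, differentiate once more, in $\xi$, at $s=0$. By Lemma \ref{lem:chart}(a),
\begin{equation}\label{cauchy2}
|\partial_zF_i(0,x)\,P_y|\lesssim\delta^{-i}M/d(y).
\end{equation}

\subsection{The interpolation formula}
Let $\kappa\ge1$ bound the valency of the components of $F(0,\cdot)$ on complex lines, as in Lemma \ref{lem:valency}, and let $N=\kappa!$. For $1\le i\le\kappa$ consider the linear map $L_i(x)=\partial_zF_{i-1}(0,x)$ on $\C^n$, and its adjoint $L_i(x)^*$. All tensors carry their Hermitian norms. For $x\notin X_0$ define
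\begin{gather*}
A_i=\frac{|F_i(0,x)|^2}{M^2},\qquad S=\sum_{i=1}^\kappa A_i^{N/i},\qquad\omega_i=\frac{A_i^{N/i-1}}{SM^2},\\
G(t,z,x)=\sum_{i=1}^\kappa\omega_i(x)\,L_i(x)^*\bigl(F_{i-1}(t,z)-F_{i-1}(0,x)\bigr),\\
H(x)=\partial_zG(0,x,x)=\sum_{i=1}^\kappa\omega_iL_i^*L_i.
\end{gather*}
Let $e_i(H)$ be the $i$th elementary symmetric function of the eigenvalues of $H$. With $k=n-j$ put
\[
Q=\frac1{e_k(H)}\sum_{i=0}^{k-1}(-1)^ie_{k-1-i}(H)\,H^i,\qquad\Pi=QH.
\]
Thus $\Pi$ is a rational function of $H$. By the Cayley--Hamilton theorem, its value at a Hermitian matrix of rank $k$ is the orthogonal projection onto the image of that matrix.

The new motion $z=\Psi(t,x)$ will be the solution of
\begin{equation}\label{E}
E(t,z,x):=(1-\Pi(x))\,(z-\tau(t,x))+Q(x)\,G(t,z,x)=0.
\end{equation}
The map $E$ is holomorphic in $(t,z)$, and
\begin{equation}\label{E0}
E(0,x,x)=0,\qquad\partial_zE(0,x,x)=1-\Pi+QH=1.
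\end{equation}
The next lemma shows in particular that the denominators do not vanish. We write $\partial$ for the derivative with respect to $x$ in any real unit direction.

\begin{lem}\label{lem:H}
For small $x\notin X_0$ the following hold.
\begin{enumerate}
\item[(a)] $S\asymp\delta^{-2N}$ and $e_k(H)\gtrsim1$.
\item[(b)] $H$, $Q$, $\Pi$ are bounded, and their derivatives are $O(1/\delta)$. At the points $(t,z_x(s),x)$ with $|s|<c$, we have $|G|\lesssim\delta$ and $|\partial G|\lesssim1$.
\item[(c)] $|(1-\Pi)n_y(t)|\lesssim\delta$ and $|(\partial\Pi)n_y(t)|\lesssim1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{cauchy1}, $A_i\lesssim\delta^{-2i}$, so $S\lesssim\delta^{-2N}$. For the lower bounds it suffices to show that every sequence $x_l\to0$ has a subsequence along which $\delta^{2N}S$ and $e_k(H)$ have positive limits. Put
\[
g_l(\zeta)=F(0,x_l+\delta_l\zeta)/M(x_l).
\]
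The values of $\delta^{2N}S$ and $H$ at $x_l$ are the values of $S$ and $H$ computed from $g_l$ at $\zeta=0$.

The $g_l$ are bounded for $|\zeta|<c$ by \eqref{chow}, and hence on every ball by Lemma \ref{lem:valency}(b). So we may assume that they converge to an entire map $g$. By Hurwitz's theorem each component of $g$ is constant or at most $\kappa$-valent on each line. Hence $g$ is a polynomial map of degree $\le\kappa$. We have $|g(0)|=1$, and $g$ has a zero on the unit sphere. So $g$ is not constant, and $\delta^{2N}S$ has a positive limit. Therefore $H(x_l)$ converges to the matrix $H_\infty\ge0$ computed from $g$.

For $g$, the weight $\omega_i$ is positive whenever $L_i\ne0$. So a vector $v\in\ker H_\infty$ is killed by all the $L_i$. As $\deg g\le\kappa$, this means that $g$ is invariant under translation by $\C v$. Hence the nonempty set $g^{-1}(0)$ has dimension at least $\dim\ker H_\infty$.

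By Lemma \ref{lem:box}(a) we may also assume that $(X_0-x_l)/\delta_l$ converges to an algebraic set $V$ of dimension $j$. Let $\zeta_0\notin V$. Then the distance from $x_l+\delta_l\zeta_0$ to $X_0$ is at least a fixed multiple of $\delta_l$. Applying \eqref{chow} at these points gives $|g|\lesssim|g(\zeta_0)|$ near $\zeta_0$, so $g(\zeta_0)\ne0$. Thus $g^{-1}(0)\subset V$ and $\dim\ker H_\infty\le j$, that is, $e_k(H_\infty)>0$.

(b) The exponents $N/i-1$ are nonnegative integers. So \eqref{cauchy1} and (a) give
\[
\omega_i\lesssim\delta^{2i}M^{-2},\quad|\partial\omega_i|\lesssim\delta^{2i-1}M^{-2},\quad|L_i|\lesssim\delta^{-i}M,\quad|\partial L_i|\lesssim\delta^{-i-1}M.
\]
All the assertions follow from these bounds, \eqref{cauchy1} and $e_k(H)\gtrsim1$.

(c) Put $d=d(y)$. If $\delta\ge cd$, use (b) and \eqref{normal}. Let $\delta<cd$, and keep $P=P_y$ fixed when differentiating in $x$. By \eqref{cauchy2},
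\[
|L_iP|\lesssim\delta^{1-i}M/d,\qquad|(\partial L_i)P|\lesssim\delta^{-i}M/d.
\]
Hence $|HP|\lesssim\delta/d$ and $|(\partial H)P|\lesssim1/d$. As $H$ is Hermitian, the matrix $H'=(1-P)H(1-P)$ satisfies
\[
|H-H'|\lesssim\delta/d,\qquad|\partial(H-H')|\lesssim1/d.
\]
For small $c$ we have $e_k\gtrsim1$ on the segment from $H$ to $H'$. So, at $x$ and at nearby points, $H'$ has rank $k$ and $\Pi(H')=1-P$. The first two derivatives of the rational function $\Pi(\cdot)$ are bounded on the segment. Therefore
\[
|\Pi-(1-P)|\lesssim\delta/d,\qquad|\partial\Pi|\lesssim|\partial(H-H')|+|H-H'|\,|\partial H'|\lesssim1/d.
\]
Now (c) follows from \eqref{normal}.
\end{proof}

\subsection{The inductive step}\label{ss:step}
We show that \eqref{E} defines a $j$-adapted motion.

\medskip\noindent\emph{Step 1. Solution on a uniform ball.}
Fix $x\notin X_0$ and substitute $z=\sigma_y(t)+x-y+\delta\zeta=z_x(t,\xi_y(t),\zeta)$. By \eqref{nearid},
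\begin{equation}\label{ztau}
z-\tau(t,x)=n_y(t)+O(\delta).
\end{equation}
By Lemma \ref{lem:H}, $E/\delta$ is a uniformly bounded holomorphic function of $(t,\zeta)$ for $|(t,\zeta)|<c$. By \eqref{E0} the uniform implicit function theorem applies. It gives a holomorphic solution $z=\Psi(t,x)$ for $|t|<c$, along which $(\partial_zE)^{-1}$ is bounded, such that
\begin{equation}\label{close}
\Psi(0,x)=x,\qquad|\Psi(t,x)-\sigma_y(t)|\lesssim\delta.
\end{equation}
By \eqref{E0} the germ of this solution at $t=0$ is unique, so $\Psi$ does not depend on the choice of $y$. Since $E$ is real analytic for $x\notin X_0$, so is $\Psi$.

\medskip\noindent\emph{Step 2. The Lipschitz estimate.}
We have
\[
\partial E=-(\partial\Pi)(z-\tau)-(1-\Pi)\,\partial\tau+(\partial Q)G+Q\,\partial G.
\]
By \eqref{ztau} and Lemma \ref{lem:H}, each term is bounded along the solution. So $\partial\Psi=-(\partial_zE)^{-1}\partial E$ is bounded. As $X_0$ has real codimension at least $2$, generic segments avoid it. Hence $\Psi$ is uniformly Lipschitz in $x$. It extends continuously over $X_0$, and the extension is holomorphic in $t$.

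\medskip\noindent\emph{Step 3. Conditions {\rm(M1)} and {\rm(M2)}.}
The map $y\mapsto\sigma_y(t)$ is continuous on $X_0\setminus Z_0$, and by \eqref{normal} also at the points of $Z_0$. So \eqref{close} gives $\Psi(t,y)=\sigma_y(t)\in X_t$ for $y\in X_0$. In particular $\Psi=\tau$ over $Z_0$, and $\Psi$ is a motion satisfying (M2).

For $x\notin X_0$, \eqref{chow} and the Schwarz lemma give
\[
|F(t,\Psi(t,x))-F(0,x)|\lesssim|t|\,|F(0,x)|.
\]
Thus $\Psi(t,x)\notin X_t$ for $|t|<c$. This is (M1) for $i=j$. For $i<j$ it follows from (M1) for $\tau$ and the injectivity of $\Psi(t,\cdot)$.

\medskip\noindent\emph{Step 4. Condition {\rm(M3)}.}
The $\omega_i$, $Q$ and $\Pi$ are quotients of real analytic functions of $x$, with denominators that have no zero outside $X_0$. So there is a real analytic germ $D(x)$, with no zero outside $X_0$, such that $DE$ is a real analytic function of $t$, $z$, $x$ and $\tau(t,x)$. Start from the map $\beta$ given by (M3) for $\tau$. By resolution of singularities \cite{H64,BM}, after shrinking $U$ and blowing up further smooth centers, $D\circ\beta$ is locally a monomial times a unit. The map
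\[
\widetilde E(t,z,\tilde x)=(DE)(t,z,\beta(\tilde x))
\]
is holomorphic in $(t,z)$ and real analytic in all variables, and $\partial_z\widetilde E(0,\beta(\tilde x),\tilde x)=D(\beta(\tilde x))\cdot1$.

Write $\Psi=\sum_\alpha\Psi_\alpha(x)t^\alpha$. Implicit differentiation shows that each $\Psi_\alpha\circ\beta$ is a real analytic map divided by a power of $D\circ\beta$. It is also bounded. A bounded quotient of an analytic function by a monomial is analytic, so each $\Psi_\alpha\circ\beta$ is real analytic on $\widetilde U$.

At a point $\tilde x_0\in\beta^{-1}(0)$, the Taylor series of these maps define a formal solution $\widehat\Psi(t,\tilde x)$ of $\widetilde E=0$. Along it $\det\partial_z\widetilde E$ is a nonzero series. By Artin's theorem \cite{A}, a formal solution of analytic equations agrees with some convergent solution $\Psi'$ to any prescribed order. Subtracting the two equations gives $J\cdot(\widehat\Psi-\Psi')=0$, where the matrix $J$ agrees to that order with $\partial_z\widetilde E$ along $\widehat\Psi$. If the order is high enough, then $\det J\ne0$, and so $\widehat\Psi=\Psi'$ converges.

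Thus $\Psi(t,\beta(\tilde x))$ is real analytic near the compact set $\{0\}\times\beta^{-1}(0)$. Since $\beta$ is proper, (M3) holds after shrinking $B$ and $U$.

\subsection{End of the proof of Theorem \ref{thm:local}}
Induction on $j$ gives an $(n-1)$-adapted motion, and Proposition \ref{prop:motion} gives $\Phi$.

Let $g$ divide $f$ and let $j\le n-1$. The set $V(g)\cap X^j=V(g,h_{n-1},\dots,h_{j+1})$ has dimension $\ge m+j$ at each of its points. So its trace on the manifold $X^j\setminus X^{j-1}$ is open and closed. Hence $V(g)$ is a union of strata.

Schemes are defined over $\R$. So if $f$ is real, then the $h_j$ and the maps $F$ are real. By induction $E$ commutes with conjugation, and by uniqueness so does $\Psi$. If $f$ is Nash, then the $h_j$ and the maps $F$ are Nash, and by induction $E$ is semialgebraic. For $x\notin X_0$, the graph of $\Psi(\cdot,x)$ is the connected component through $(0,x)$ of $\{|t|<c,\ E=0,\ \det\partial_zE\ne0\}$. Hence $\Psi$ is semialgebraic. Both properties pass to $\Phi$ in the proof of Proposition \ref{prop:motion}.\qed

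\part{Applications.}

\section{Generic equisingularity along an analytic subset}\label{sec:generic}

Let $\cX$ be a complex space and let $Y\subset\cX$ be an irreducible closed analytic subset of dimension $m$. Let $\cW$ be a finite list of closed analytic subsets containing $Y$, one of which is $\cX$.

Let $e=e(Y)$ be the minimum over $Y$ of the embedding dimension of $\cX$. Let $Y^\circ$ be the set of regular points of $Y$ at which this minimum is attained. Then $Y\setminus Y^\circ$ is a proper analytic subset of $Y$. Put $n=e+1-m$.

\begin{defi}
A \emph{presentation} at $p\in Y^\circ$ consists of
\begin{enumerate}
\item an embedding of $(\cX,p)$ in a smooth germ $(M,p)$ of dimension $e+1$;
\item for each member of $\cW$, a finite system of generators of its ideal in $\mathcal O_{M,p}$; we denote by $f$ the product of all these generators;
\item an embedding $\iota:(\C^n,0)\to(M,p)$, transverse to $Y$, with $f\circ\iota\ne0$.
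\end{enumerate}
Let $\nu(p)$ be the minimum of $\nu(f\circ\iota)$ over all presentations at $p$. Let $Y^*\subset Y^\circ$ be the set of points at which $\nu(p)$ takes its smallest value.
\end{defi}

Presentations exist, because the ideals in (2) are nonzero. The minima exist, because $\N^{2n}$ is well ordered. So $Y^*\ne\emptyset$.

\begin{thm}\label{thm:generic}
The set $Y\setminus Y^*$ is a nowhere dense closed analytic subset of $Y$. For $p\in Y^*$, every holomorphic retraction $(\cX,p)\to(Y,p)$ has a Lipschitz fibration preserving all members of $\cW$.
\end{thm}

\begin{proof}
Take a chart about an arbitrary point of $Y$, in which $\cX$ is closed in an open set $U\subset\C^N$ with $N\ge e+1$. We may assume that the ideal sheaves of $Y$ and of the members of $\cW$ are generated on $U$ by finitely many holomorphic functions. We claim that for each $p\in Y^*\cap U$ there is a closed analytic set $Z_p\subset Y\cap U$ with
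\begin{equation}\label{Zp}
(Y\setminus Y^*)\cap U\subset Z_p,\qquad p\notin Z_p.
\end{equation}
Granting this, $(Y\setminus Y^*)\cap U$ is the intersection of $Y\cap U$ with all the $Z_p$, and so is analytic. As $Y$ is irreducible and $Y^*\ne\emptyset$, the first assertion follows.

To prove the claim, choose $N-e-1$ of the generators of the ideal of $\cX$ with independent differentials at $p$. Let $J$ be a maximal minor of their Jacobian matrix with $J(p)\neq0$. On $\{J\ne0\}$ they define a manifold $M\supset\cX\cap\{J\neq0\}$, on which the $e+1$ remaining coordinates $z$ are local coordinates. Any two embeddings of a germ in smooth germs of the same dimension are isomorphic. So some minimal presentation at $p$ uses this $M$. Its generators and its slice have the form
\begin{equation}\label{pres}
g_k=\sum_lc_{kl}\,G_l,\qquad z(\iota(x))=z(p)+P(x).
\end{equation}
Here the $G_l$ are the generators on $U$ of the relevant ideal, the $c_{kl}$ are power series in $z-z(p)$, and $P(0)=0$.

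Let $a$ be the polynomial given by Proposition \ref{prop:usc} for $f\circ\iota$. Truncate the $c_{kl}$ and $P$ at a high order. By Nakayama's lemma we still have a presentation, and $a(f\circ\iota)$ is unchanged. Now the $g_k$ and $f$ are holomorphic on all of $U$. For $q\in Y\cap U$ with $J(q)\ne0$, define $\iota_q:(\C^n,0)\to(M,q)$ by
\[
z(\iota_q(x))=z(q)+P(x).
\]
Each Taylor coefficient of $f\circ\iota_q$ is a holomorphic function of $q\in U$ divided by a power of $J(q)$.

Let $Z_p$ be the set of $q\in Y\cap U$ at which one of the following conditions fails:
\begin{itemize}
\item $q\in Y^\circ$ and $J(q)\ne0$;
\item for each member of $\cW$, the corresponding $g_k$ and the equations of $M$ generate its ideal at $q$;
\item $\iota_q$ is transverse to $Y$;
\item $a(f\circ\iota_q)\ne0$.
\end{itemize}
The second condition fails on the support of a coherent sheaf. Given the first, the third and fourth fail on the zero sets of finitely many holomorphic functions on $U$, obtained by clearing powers of $J$. So $Z_p$ is closed and analytic, and $p\notin Z_p$. At a point $q\notin Z_p$ we have a presentation, and Proposition \ref{prop:usc} gives $\nu(q)\le\nu(f\circ\iota_q)\le\nu(p)$. Hence $q\in Y^*$, which proves \eqref{Zp}.

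Now let $p\in Y^*$ and take a minimal presentation at $p$. Choose coordinates $(t,x)$ on $M$ with $Y=\{x=0\}$ and $\iota(x)=(0,x)$. For small $t$, the same generators and the slice $x\mapsto(t,x)$ form a presentation at $(t,0)$. Therefore
\[
\nu(f_t)\ge\nu((t,0))\ge\nu(p)=\nu(f_0).
\]
By Proposition \ref{prop:usc}, $\nu(f_t)$ is constant. Extend the given retraction to $M$ and apply Theorem \ref{thm:local}. Each member of $\cW$, including $\cX$, is an intersection of zero sets of factors of $f$, and so is a union of strata of the tower. Thus the Lipschitz fibration restricts to one on $\cX$ that preserves the members of $\cW$.
\end{proof}

\begin{rem}\label{rem:local}
Since $Y^*$ is open and dense, it is the set of points of $Y^\circ$ near which $\nu$ is constant. Likewise $Y^\circ$ is the set of regular points of $Y$ near which the embedding dimension of $\cX$ is constant on $Y$.
\end{rem}

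\section{Canonical stratification and Whitney fibering conjecture}

\subsection{The complex case}

\begin{thm}\label{thm:main}
Let $\cX$ be a complex space and let $\cV=\{V_i\}$ be a locally finite family of closed analytic subsets. There is an analytic stratification of $\cX$ with the following properties.
\begin{enumerate}
\item Each $V_i$ is a union of strata.
\item For every stratum $S$ and every $p\in S$, every holomorphic retraction $(\cX,p)\to(S,p)$ has a Lipschitz fibration preserving the strata.
\item The filtration commutes with restriction to open subsets and with isomorphisms of pairs $(\cX,\cV)$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\cX_i=\cX$ for $i\ge\dim\cX$. Suppose that $\cX_i$ is defined for $i\ge m$, with $\dim\cX_m\le m$. For each $m$-dimensional irreducible component $Y$ of $\cX_m$, apply Theorem \ref{thm:generic} to the list $\cW$ formed by $\cX$, the sets $\cX_m,\dots,\cX_{e(Y)}$, and those $V_i$ that contain $Y$. Let $\cX_{m-1}$ be the union of
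\begin{itemize}
\item the singular locus of $\cX_m$ and its components of dimension $<m$;
\item the sets $Y\cap V_i$ with $Y\not\subset V_i$;
\item the sets $Y\setminus Y^*$.
\end{itemize}
This is a locally finite union of closed analytic sets of dimension $<m$. So we obtain an analytic stratification, whose $m$-dimensional strata are the connected manifolds $Y\setminus\cX_{m-1}$. Property (1) is clear.

Let $p\in Y\setminus\cX_{m-1}$. The fibration of Theorem \ref{thm:generic} preserves $\cX_i$ for $m\le i\le e(Y)$. Near $p$, the set $\cX_i$ is empty for $i<m$, and equals $\cX$ for $i>e(Y)$ because $\dim_p\cX\le e(Y)$. The leaves are connected, so the strata are preserved. This proves (2).

By Remark \ref{rem:local}, a point $p\in\cX_m$ lies outside $\cX_{m-1}$ exactly when the following holds near $p$: the set $\cX_m$ is a manifold of dimension $m$, each $V_i$ contains it or misses it, and the embedding dimension of $\cX$ and the function $\nu$ are constant on it. By descending induction on $m$, these conditions depend only on the isomorphism class of the germ of $(\cX,\cV)$ at $p$. This proves (3).
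\end{proof}

\begin{cor}\label{cor:whitney}
Whitney's fibering conjecture holds for every closed analytic subset $V$ of every open set $U\subset\C^N$. The map $\phi$ can be chosen bi-Lipschitz and arc-wise analytic, and the stratification satisfies Whitney's conditions {\rm(a)}, {\rm(b)} and Verdier's condition {\rm(w)}.
\end{cor}

\begin{proof}
Take $\cX=U$ and $\cV=\{V\}$, and use the retraction whose fibers are parallel to the normal plane at $p_0$. A Lipschitz fibration changes the distance to the stratum by a bounded factor, so it is regular in the sense of \cite{PP}. By \cite[Theorem 7.1]{PP}, a stratification with regular arc-wise analytic trivializations satisfies (w), and (w) implies (a) and (b).
\end{proof}

\subsection{The real case}

\begin{thm}\label{thm:real}
Suppose that $\cX$ has an antiholomorphic involution preserving each $V_i$, with fixed set $\cX_\R$. Then the sets $\cX_i\cap\cX_\R$ form a real analytic stratification of $\cX_\R$, compatible with the sets $V_i\cap\cX_\R$. Every germ of real analytic retraction onto a stratum has a real Lipschitz fibration preserving the strata.
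\end{thm}

By complexification \cite{WB}, this applies to any finite family of subsets of a real analytic manifold that are defined by global analytic equations. In particular it applies to germs of real analytic sets.

\begin{proof}
Schemes are real, so conjugating the coefficients of a series does not change its signature. Hence the $\cX_i$ are invariant under the involution. The fixed locus of $\cX_i\setminus\cX_{i-1}$ is then empty or a real analytic manifold of dimension $i$.

Let $p$ be a real point of a stratum. In the proof of Theorem \ref{thm:generic} take an equivariant chart and real generators $G_l$. Fix the number of generators $g_k$ and the order of truncation in \eqref{pres}. The coefficient vectors $(c_{kl},P)$ that give a presentation with $a(f\circ\iota)\ne0$ form a nonempty Zariski open subset of a complex affine space. This set contains a real point. So there is a real minimal presentation, and we may take real coordinates $(t,x)$. Extend the retraction to a real holomorphic retraction of $M$. By Theorem \ref{thm:local} the fibration commutes with conjugation, and its restriction to the real points is the required one.
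\end{proof}

\subsection{Sharpness}

\begin{example}[\cite{W}]\label{ex:four}
Let $V=\{xy(x+y)(y-tx)=0\}\subset\K^3$. In any locally topologically trivial analytic stratification compatible with $V$, a generic point of the $t$-axis lies on a stratum that is open in this axis. Suppose that the projection to the axis were trivialized there by a $C^1$ diffeomorphism preserving $V$. Its differentials along the axis would identify the nearby quadruples of lines linearly. This is impossible, since their cross-ratio varies. So bi-Lipschitz cannot be replaced by $C^1$ in Theorems \ref{thm:main} and \ref{thm:real}.
\end{example}

\begin{rem}
We do not claim that our stratification is the coarsest one admitting Lipschitz fibrations, or that it satisfies Mostowski's conditions. The towers that refine it locally depend on choices. Real analytic sets without a complexification are covered only locally.
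\end{rem}

\section{Algebraic case}

\begin{thm}
If $\cX$ is a complex algebraic variety and $\cV$ is a finite family of algebraic subsets, then the stratification of Theorem \ref{thm:main} is algebraic. For Nash retractions the Lipschitz fibrations can be chosen semialgebraic.
\end{thm}

\begin{proof}
In the proof of Theorem \ref{thm:generic} use affine charts and polynomial generators. Then the sets $Z_p$ are algebraic, and hence so is $Y\setminus Y^*$. The truncated presentation \eqref{pres} is minimal and Nash, and the coordinates $(t,x)$ can be chosen Nash. Now apply the last assertion of Theorem \ref{thm:local}.
\end{proof}

\begin{thm}\label{thm:families}
Let $T$ be a complex algebraic variety and let $\{V_i\}$ be a finite family of algebraic subsets of $T\times\proj^{n-1}$. There is an algebraic stratification of $T$ with the following property. Each point $t_0$ has a neighborhood $B$ in its stratum over which the projection has a semialgebraic bi-Lipschitz arc-wise analytic trivialization
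\[
\Phi:B\times\proj^{n-1}\to B\times\proj^{n-1},
\]
equal to the identity over $t_0$ and preserving every $V_i$.
\end{thm}

\begin{proof}
By Noetherian induction it suffices to treat a nonempty Zariski open subset of a smooth irreducible affine $T$. Choose equations of the $V_i$ that are homogeneous in $x$, and let $f(t,x)$ be the product of $x_1$ and of all the nonzero ones. By Proposition \ref{prop:usc}, $\nu(f_t)$ is defined and minimal on a nonempty Zariski open set. Take $t_0$ in this set.

The functions $h_j$ and the maps $F$ of Lemma \ref{lem:chow} are homogeneous in the space variable. It follows that, for $\lambda\in\C^*$,
\[
H(\lambda x)=H(x),\qquad G(t,\lambda z,\lambda x)=\lambda G(t,z,x).
\]
By induction on $j$ and uniqueness in \eqref{E}, all the motions satisfy $\Psi(t,\lambda x)=\lambda\Psi(t,x)$. The last one extends by homogeneity to $B\times\C^n$ and descends to $B\times\proj^{n-1}$, as do its inverse and the tower. The required properties follow from Theorem \ref{thm:local} by using local sections of $\C^n\setminus\{0\}\to\proj^{n-1}$.
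\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Subanalytic families of holomorphic functions}

A family of maps is \emph{subanalytic} if their graphs are fibers of one set definable in the o-minimal structure $\R_{an}$; see \cite{DM}. Such families have bounded valency. For a systematic use of this kind of bound see \cite{BN}.

\begin{lem}\label{lem:valency}
Let $\mathcal F$ be a subanalytic family of holomorphic functions on the unit ball $\mathbb B\subset\C^k$. There is $\kappa\ge1$ such that, on each complex line, each $g\in\mathcal F$ is constant or takes each value at most $\kappa$ times, counted with multiplicity. For fixed $r<1$ and $\varepsilon>0$ the following hold uniformly in $g\in\mathcal F$.
\begin{enumerate}
\item[(a)] $\sup_{r\mathbb B}|g|\lesssim\max_{|\alpha|\le\kappa}|\partial^\alpha g(0)|$.
\item[(b)] $\sup_{r\mathbb B}|g|\lesssim\sup_{B'}|g|$ for every ball $B'\subset r\mathbb B$ of radius $\varepsilon$.
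\item[(c)] If $g$ has no zero, then $|g|\asymp|g(0)|$ on $r\mathbb B$.
\end{enumerate}
\end{lem}

\begin{proof}
By o-minimality, the finite sets of the form $\{g=w\}\cap(\text{line})$ have bounded cardinality. Perturbing $w$ accounts for multiplicities. Cartwright's theorem \cite[Chapter 2]{Ha} states that a function $\sum a_iz^i$ that is at most $\kappa$-valent in the unit disc is bounded on $|z|\le r$ by
\[
C(\kappa)\,(1-r)^{-2\kappa}\max_{i\le\kappa}|a_i|.
\]
Applied on the lines through $0$, it gives (a).

Normalize the nonzero members of $\mathcal F$ so that the right side of (a) is $1$. By Montel's theorem they form a relatively compact set of holomorphic functions on $\mathbb B$, whose closure does not contain $0$. Now (b) follows from the identity principle, and (c) from Hurwitz's theorem.
\end{proof}

\begin{rem}\label{rem:definable}
The families in the proof of Theorem \ref{thm:local} are obtained from finitely many restricted analytic functions and from the subanalytic map $\tau$. The operations used are first-order definitions, choices of points and radii, and passage to a sheet of a finite covering. Choices can be made definably. A sheet is a connected component, and the connected components of the members of a definable family form a definable family. So all these families are subanalytic.
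\end{rem}

\section{Characteristic polynomials and their discriminants}\label{app:disc}

Let $u\in\mm^{\oplus(n-j)}$, let $\pi:\C^n\to\C^j$ be linear, and suppose that $\mu=\mu(u,\pi)$ is finite. Then $\C\{x\}/(u)$ is Cohen--Macaulay, and so is free of rank $\mu$ over $\C\{z\}$, where $z=\pi x$. The germ $V(u)$ has pure dimension $j$, and $\pi$ is finite and open on it. By definition, $\chi_{u,\pi,\ell}(z;w)$ is the characteristic polynomial of multiplication by $\ell$ on this module. Its roots $w_1,\dots,w_\mu$ are the values of $\ell$ on the fiber over $z$, with multiplicities.

The generalized discriminants \cite[Appendix II]{PP}
\[
D_k=\sum_{|I|=k}\ \prod_{a<b,\ a,b\in I}(w_a-w_b)^2,\qquad1\le k\le\mu,
\]
are polynomials in the coefficients of $\chi$. The number of distinct roots at $z$ is the largest $k$ with $D_k(z)\ne0$. If $k$ is the largest index with $D_k\not\equiv0$, we call $D_k$ the \emph{reduced discriminant} of $\chi$ and $\mu-k$ its \emph{defect}.

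The \emph{Zariski topology} on tuples of series has as a basis the sets $\{a\ne0\}$, where $a$ is a polynomial in finitely many Taylor coefficients. A function on a subset is \emph{regular} if it is locally a quotient of two such polynomials with nonvanishing denominator. A series-valued map is regular if all its Taylor coefficients are. Regular maps are continuous, and their compositions are regular.

\begin{lem}\label{lem:regular}
The colength is Zariski upper semicontinuous in $(u,\pi)$. For fixed $\pi$, $\ell$ and $\mu<\infty$, on the set $\{u:\mu(u,\pi)=\mu\}$ the polynomial $\chi_{u,\pi,\ell}$ is regular in $u$, and its defect is upper semicontinuous.
\end{lem}

\begin{proof}
By Nakayama's lemma, $\mu(u,\pi)\le\mu$ if and only if $(u,\pi)+\mm^{\mu+1}$ has codimension $\le\mu$. This is an open rank condition.

Locally on $\{\mu(u,\pi)=\mu\}$, fixed monomials $m_1,\dots,m_\mu$ form a basis of $\C\{x\}/(u,\pi)$. Then the $m_az^\alpha$ with $|\alpha|<l$ form a basis of $\C\{x\}/((u)+(z)^l)$, and $\mm^{\mu l}\subset(u)+(z)^l$. So the matrix of multiplication by $\ell$, modulo $(z)^l$, is uniquely determined by a finite linear system of full row rank whose coefficients are Taylor coefficients of $u$ or constants. By Cramer's rule this matrix is regular in $u$. Hence $\chi$ and the $D_k$ are regular, and $D_k\not\equiv0$ is an open condition.
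\end{proof}

\begin{lem}\label{lem:family}
Let $u\in\C\{t,x\}^{n-j}$ with $u(t,0)\equiv0$, and let $\ell$ range over a finite spanning set of linear forms. Suppose that $\mu(u_t,\pi)$ is finite and constant, and that the defects of the $\chi_{u_t,\pi,\ell}$ are constant. Then the fiber of $V(u)$ over $(t,0)\in\C^m\times\C^j$ is one point. The polynomials $\chi_{u_t,\pi,\ell}$ and the product $\Delta$ of their reduced discriminants are holomorphic in $(t,z)$. Over a small ball in $\{\Delta\ne0\}$, the set $V(u)$ is a disjoint union of holomorphic sheets, and the values of each $\ell$ on two sheets agree everywhere or nowhere.
\end{lem}

\begin{proof}
The module $\C\{t,x\}/(u)$ is free of rank $\mu=\mu(u_0,\pi)$ over $\C\{t,z\}$. The point $(t,0)$ already has multiplicity $\mu$ in its fiber, so it is the whole fiber. Hence the characteristic polynomial of $\ell$ on this module specializes to $\chi_{u_t,\pi,\ell}$ for every small $t$.

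Let $\mu-k$ be the common defect. The $D_l$ with $l>k$ vanish for every $t$, and so vanish identically. Thus on $\{\Delta\neq0\}$ the number of distinct roots is constant, and these roots are locally holomorphic. Prescribing one root for each form of a basis gives finitely many disjoint graphs, whose union contains $V(u)$. Since $V(u)$ has pure dimension $m+j$, it is the union of some of them. On each of these, each $\ell$ coincides with one of the distinct roots of its characteristic polynomial.
\end{proof}

\end{document}
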